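\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}

\begin{document}

\title{Random Moduli in the Determinant Method\\ and the Values of Non-singular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be an integer polynomial in $n\geq 2$ variables whose leading form is non-singular, positive definite and of degree $d>2^{2n-1}$. We prove an asymptotic formula, with a power saving, for the number of integers up to $T$ represented by $f$. In the same range of degrees we show that almost all positive solutions of $x_1^d+\dots+x_n^d=y_1^d+\dots+y_n^d$ are trivial; for general $n$ this was known when $d\geq(2n-1)^{4n}$. The proofs use a form of the determinant method in which one modulus serves in all codimensions, and a bound for the dimension of the locus swept out by subvarieties of small degree in a non-singular hypersurface.
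\end{abstract}

\section{Introduction}

A polynomial whose degree is large compared with its number of variables should rarely take the same value twice, unless a symmetry forces it to. For binary forms this principle is a theorem, and it determines how many integers the form represents. Here we treat any number of variables. We develop two tools:
\begin{itemize}
\item[$(i)$] a covering of the integer points of a variety by subvarieties of small degree, which builds on the determinant method of Bombieri--Pila, Heath-Brown and Salberger (\cite{BP89}, \cite{HB02}, \cite{Sal23});
\item[$(ii)$] a restriction on how such subvarieties can move inside a non-singular hypersurface.
\end{itemize}
We call a form \emph{non-singular} if its partial derivatives have no common complex zero other than the origin. We write $|\bx|$ for the maximum norm, and for $d>2^{2n-1}$ we put
\[
\kappa:=\min\Big\{\frac12,\ 1-2d^{-\frac{1}{2n-1}}\Big\}>0 .
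\]

\begin{thm}\label{thm:values}
Let $n\geq 2$, and let $f\in\ZZ[X_1,\dots,X_n]$ have degree $d>2^{2n-1}$ and non-singular leading form $F$. Put
\[
R(f,T):=|\{k\in f(\ZZ^n):|k|\leq T\}|.
\]
Then $R(f,T)\gg_f T^{n/d}$ for large $T$. If $F$ is positive definite, then for every $\varepsilon>0$
\[
R(f,T)=W_fV_F\,T^{\frac nd}+O_{f,\varepsilon}\big(T^{\frac{n-\kappa}{d}+\varepsilon}\big),
\]
where $V_F$ is the volume of $\{\bx\in\mathbb{R}^n:F(\bx)\leq1\}$ and $W_f$ is the positive rational number defined in \eqref{eq:W}.
\end{thm}

\begin{rem}
For binary forms of degree $d\geq3$ and non-zero discriminant, the lower bound is due to Erd\H{o}s and Mahler \cite{EM38}. The asymptotic formula was proved by Hooley \cite{Hoo67} for irreducible cubic forms of non-square discriminant, and by Stewart and Xiao \cite{SX19} for all these binary forms, definite or not.
\end{rem}

Theorem \ref{thm:values} comes from a statement about coincidences of values. Let $\mathcal{G}(f,g)$ be the set of invertible affine maps $\gamma:\QQ^n\to\QQ^n$ with $g\circ\gamma=f$.

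\begin{thm}\label{thm:paucity}
Let $n\geq2$, and let $f,g\in\ZZ[X_1,\dots,X_n]$ have degree $d>2^{2n-1}$ and non-singular leading forms. Then $\mathcal{G}(f,g)$ is finite. Moreover, all but $O_{f,g,\varepsilon}(B^{n-\kappa+\varepsilon})$ of the points $\bx\in\ZZ^n$ with $|\bx|\leq B$ have the following property: if $\by\in\ZZ^n$, $|\by|\leq B$ and $g(\by)=f(\bx)$, then $\by=\gamma\bx$ for some $\gamma\in\mathcal{G}(f,g)$.
\end{thm}

In particular, if both leading forms are positive definite and $\mathcal{G}(f,g)$ is empty, then $f$ and $g$ have only $O(T^{(n-\kappa)/d+\varepsilon})$ common values up to $T$. Both theorems are deduced from the following bound for hypersurfaces. For $X\subset\Aff^N$ we set $X(B):=\{\bx\in X\cap\ZZ^N:|\bx|\leq B\}$.

\begin{thm}\label{thm:hyp}
Let $N\geq4$, and let $X\subset\Aff^N$ be defined by an integer polynomial of degree $d>2^{N-1}$ with non-singular leading form.
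\begin{itemize}
\item[$(i)$] If $N=2n$, then $X$ contains finitely many affine subspaces of dimension $n$. At most $O_{X,\varepsilon}(B^{n-\kappa+\varepsilon})$ points of $X(B)$ lie outside those which are defined over $\QQ$.
\item[$(ii)$] If $N=2n+1$, then $|X(B)|\ll_{X,\varepsilon}B^{n+d^{-1/(2n)}+\varepsilon}$.
\end{itemize}
In both cases $|X(B)|\ll_X B^{N/2}$.
\end{thm}

\begin{cor}\label{cor:powers}
Let $n\geq2$ and $d>2^{2n-1}$. The equation
\begin{equation}\label{eq:powers}
x_1^d+\dots+x_n^d=y_1^d+\dots+y_n^d
\end{equation}
has $n!\,B^n+O_{n,d,\varepsilon}(B^{n-\kappa+\varepsilon})$ solutions in positive integers not exceeding $B$. The number of integers up to $T$ which are sums of $n$ positive $d$-th powers is
\[
\frac{\Gamma(1+1/d)^n}{n!\,\Gamma(1+n/d)}\,T^{\frac nd}+O_{n,d,\varepsilon}\big(T^{\frac{n-\kappa}{d}+\varepsilon}\big).
\]
\end{cor}

\begin{rem}
The closest earlier work is that of Salberger and Wooley \cite{SW10}. For complete intersections of very large degree they obtained, outside linear spaces, bounds below the square root of the size of the box. In particular they showed that almost all solutions of \eqref{eq:powers} are trivial when $d\geq(2n-1)^{4n}$. Thus, in very large degree, results of the above kind are due to them or are accessible from their work. What is new here is the range of $d$. For example, when $n=4$ their condition reads $d\geq7^{16}>3\cdot10^{13}$, and ours reads $d\geq129$. For $n\leq3$ the equation \eqref{eq:powers} has been treated in smaller degrees: for $n=3$, Browning and Heath-Brown \cite{BH04} reached $d\geq33$, and Salberger \cite{Sal05} went lower. Our theorems give the range $d\geq33$ for every non-singular ternary form.
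\end{rem}

\begin{rem}
One expects the asymptotic formulas in Theorem \ref{thm:values} and Corollary \ref{cor:powers} to hold as soon as $d>n$. We do not reach this range: our argument needs moduli smaller than $B^{1/2}$, and this is the source of the condition $d>2^{2n-1}$.
\end{rem}

\subsubsection*{Organization of the paper}
Section \ref{sec:det} contains the covering result, and Section \ref{sec:geo} the geometry of subvarieties of small degree. The two are combined in Section \ref{sec:hyp} to give Theorem \ref{thm:hyp}. The statements about values are derived in Section \ref{sec:values}.

\section{The determinant method}\label{sec:det}

Varieties are taken over $\CC$. The degree of an irreducible affine variety is that of its projective closure, and the degree of a reducible variety is the sum of the degrees of its components. We use three standard facts about an irreducible $Z\subset\Aff^N$ of dimension $j$ and degree $\delta$.
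\begin{itemize}
\item[(A)] If $W$ is the zero set of a family of polynomials of degree at most $k$, where $k\geq 1$, then $\deg(Z\cap W)\leq\delta k^N$.
\item[(B)] If $A_1,\dots,A_N\subset\CC$ have at most $a$ elements each, then $|Z\cap(A_1\times\dots\times A_N)|\leq\delta a^j$.
\item[(C)] At each non-singular point of $Z$, the conormal space is spanned by the differentials of the polynomials of degree at most $\delta$ vanishing on $Z$. Hence $\Sing Z$ is cut out on $Z$ by polynomials of degree at most $N\delta$.
\end{itemize}
The first two follow from B\'ezout's theorem by induction on $j$. For the third one pulls back the equations of general linear projections of $Z$ to $\Aff^{j+1}$, as in the proof of \cite[Theorem 1]{Mum70}.

\subsection{One auxiliary hypersurface}

\begin{defn}
Let $Z\subset\Aff^N$ be irreducible of dimension $j$, and let $\bx\in Z\cap\ZZ^N$. A prime $p$ is \emph{good} for $(Z,\bx)$ if there are $N-j$ integer polynomials vanishing on $Z$ whose Jacobian matrix at $\bx$ has rank $N-j$ modulo $p$. Otherwise $p$ is \emph{bad}.
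\end{defn}

The next lemma is the basic step of the $p$-adic determinant method (\cite{HB02}, \cite{Sal07}). We include a proof of the version that we need.

\begin{lem}\label{lem:det}
Let $j\geq1$ and $\delta^{-1/j}<\vartheta<1$. There are $k$ and $B_0$, depending only on $j,\delta,\vartheta$, with the following property. Let $B\geq B_0$, let $Z\subset\Aff^N$ be irreducible of dimension $j$ and degree $\delta$, and let $\bx\in Z(B)$. Let $r\geq B^\vartheta$ be a product of distinct primes which are good for $(Z,\bx)$. Then some polynomial of degree at most $k$ vanishes at every $\by\in Z(B)$ with $\by\equiv\bx\pmod r$, but does not vanish identically on $Z$.
\end{lem}

\begin{proof}
For general linear forms $\ell_0,\dots,\ell_j$, the element $\ell_0$ of $\CC(Z)$ has degree $\delta$ over the purely transcendental field $\CC(\ell_1,\dots,\ell_j)$. So for every integer $a\geq0$, the polynomials of degree at most $a+\delta-1$ span a space of functions on $Z$ of dimension at least $\delta\binom{a+j}{j}\geq\delta a^j/j!$. List the monomials in $N$ variables by increasing degree, and keep those which are linearly independent on $Z$ of their predecessors. This gives monomials $m_1,m_2,\dots$, linearly independent on $Z$, with
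\[
\deg m_t\leq(j!\,t/\delta)^{1/j}+\delta .
\]
Put $A:=\sum_{t\leq h}(j!\,t)^{1/j}$. Since $A/h\to\infty$ with $h$, we can fix $h$ such that
\begin{equation}\label{eq:h}
(\vartheta-\delta^{-1/j})A>(j+\delta+1)h .
\end{equation}
Take $B_0:=h$. Let $\by_1,\dots,\by_h\in Z(B)$ be congruent to $\bx$ modulo $r$, and put $\Delta:=\det(m_t(\by_i))_{t,i\leq h}$. Then
\[
|\Delta|\leq h^hB^{A\delta^{-1/j}+\delta h}\leq B^{A\delta^{-1/j}+(\delta+1)h}.
\]

Let $p\mid r$. As $p$ is good, the implicit function theorem over $\ZZ_p$ and the uniqueness in Hensel's lemma give $\varphi\in\ZZ_p[[U_1,\dots,U_j]]^N$ and $\bu_i\in p\ZZ_p^j$ such that $\by_i=\varphi(\bu_i)$. Write $m_t\circ\varphi=\sum_\alpha c_{t,\alpha}U^\alpha$. By the Cauchy--Binet formula, $\Delta$ is a convergent $\ZZ_p$-linear combination of determinants $\det(\bu_i^{\alpha_t})$ with distinct multi-indices $\alpha_1,\dots,\alpha_h$. Such a determinant is divisible by $p^{\sum|\alpha_t|}$. There are at most $(a+j)^j/j!$ multi-indices of size at most $a$, so $\sum|\alpha_t|\geq A-jh$.

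Hence $\Delta\neq0$ would imply $|\Delta|\geq r^{A-jh}\geq B^{\vartheta A-jh}$, contrary to \eqref{eq:h}. Therefore all these determinants vanish, and a non-trivial linear combination of $m_1,\dots,m_h$ has the required property.
\end{proof}

\subsection{A covering by subvarieties of small degree}

The subvarieties produced by Lemma \ref{lem:det} depend on $r$, so the primes dividing $r$ may well be bad for them. If one continues with a new modulus at each step, the numbers of residue classes multiply. The following result shows that one modulus is enough.

\begin{prop}\label{prop:cover}
Let $X\subset\Aff^N$ be irreducible and let $0<\vartheta<\theta<1$. For large $B$ there exist
\begin{itemize}
\item[$(i)$] a set $\mathcal{Q}$ of $O(1)$ squarefree integers $q\leq B^\theta$, each with $O(1)$ prime factors, and
\item[$(ii)$] for each $q\in\mathcal{Q}$ and $\xi\in(\ZZ/q\ZZ)^N$, a family $\mathcal{Z}(q,\xi)$ of $O(1)$ irreducible subvarieties $Z\subset X$ with
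\[
\deg Z\leq\vartheta^{-\dim Z},
\]
\end{itemize}
such that every $\bx\in X(B)$ lies on a member of $\mathcal{Z}(q,\bx\bmod q)$ for some $q\in\mathcal{Q}$. The implied constants depend only on $N$, $\deg X$, $\vartheta$ and $\theta$.
\end{prop}

Points are allowed as members of $\mathcal{Z}(q,\xi)$. For each $\delta\geq1$, fix an integer $k(\delta)\geq N\delta$ which is at least the number $k$ of Lemma \ref{lem:det} for every $1\leq j\leq N$ with $\delta>\vartheta^{-j}$. We first construct a substitute of bounded degree for the Zariski closure of a finite set.

\begin{lem}\label{lem:closure}
There is an integer $\Lambda$, depending only on $N$, $\deg X$ and $\vartheta$, with the following property. For $B\geq2$ one can attach to each pair $(\bx,S)$ with $\bx\in S\subset X(B)$ an irreducible variety $Z=Z(\bx,S)$, with $\bx\in Z\subset X$, in such a way that:
\begin{itemize}
\item[$(i)$] $\deg Z\leq\Lambda$, and for fixed $S$ at most $\Lambda$ varieties $Z(\bx,S)$ occur;
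\item[$(ii)$] every polynomial of degree at most $k(\deg Z)$ which vanishes on $S\cap Z$ vanishes on $Z$;
\item[$(iii)$] the product of the primes which are bad for $(Z,\bx)$ is at most $B^\Lambda$;
\item[$(iv)$] if $S_0\supset S_1\supset\cdots$ all contain $\bx$, then $Z(\bx,S_v)\neq Z(\bx,S_{v-1})$ for at most $\Lambda$ indices $v$.
\end{itemize}
\end{lem}

\begin{proof}
Fix a total order on the irreducible subvarieties of $X$. Put $Z_0:=X$, and suppose that an irreducible $Z_i\ni\bx$ has been defined. Let $I_i$ be the space of complex polynomials of degree at most $k(\deg Z_i)$ which vanish on $S\cap Z_i$. If some element of $I_i$ does not vanish on $Z_i$, let $W_i$ be the zero set of $I_i$ in $Z_i$; note that $\bx\in W_i$ in this case. Otherwise let $W_i:=\Sing Z_i$. If $\bx\in W_i$, let $Z_{i+1}$ be the first irreducible component of $W_i$ containing $\bx$. If $\bx\notin W_i$, stop and put $Z(\bx,S):=Z_i$.

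The dimension drops at each step, so the process stops at an index $l\leq N$. By (A) and (C), all the $Z_i$ and $W_i$ have bounded degree. Since $W_i$ is determined by $Z_i$ and $S$, we obtain $(i)$. The stopping rule gives $(ii)$, and it also shows that $\bx$ is a non-singular point of $Z$.

By $(ii)$, the space $I_l$ consists of all polynomials of degree at most $k(\deg Z)$ vanishing on $Z$. It is also the kernel of an integer matrix with a bounded number of columns and entries of size $B^{O(1)}$. By Cramer's rule it has a basis of integer polynomials with coefficients of size $B^{O(1)}$. By (C), the Jacobian matrix of this basis at $\bx$ has a non-zero minor of order $N-\dim Z$. This minor has size $B^{O(1)}$ and is divisible by every bad prime, which proves $(iii)$.

For $(iv)$, attach to $(\bx,S)$ the vector $(\dim I_0,\dots,\dim I_l,0,\dots,0)\in\ZZ^{N+1}$. It takes a bounded number of values. Let $\bx\in S'\subset S$, and suppose that the constructions for $S$ and $S'$ agree up to the variety $Z_i$. Then $I_i(S)\subset I_i(S')$, and if these spaces are equal the next step is the same for $S$ and $S'$. So either the two constructions agree throughout, or the vector attached to $S'$ is larger in the lexicographic order. This proves $(iv)$.
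\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Choose $0<\eta<1$ so small that $\tau:=\vartheta/(1-\eta)$ satisfies $(1+\eta)\tau<\theta$. Put
\[
L:=\lceil2\Lambda/\eta\rceil,\qquad w:=\lceil L/\eta\rceil,\qquad P:=B^{\tau/w}.
\]
For large $B$ we can pick a set $\mathcal{P}$ of exactly $w+L+\lceil2\Lambda w/(\eta\tau)\rceil$ primes in $(P,2P]$. Let $\mathcal{Q}$ consist of the products of $v$ distinct primes of $\mathcal{P}$, for $w<v\leq w+L$. These products are at most $2^{w+L}B^{(1+\eta)\tau}\leq B^\theta$. Put
\[
S(q,\xi):=\{\by\in X(B):\by\equiv\xi\ (\mathrm{mod}\ q)\}.
\]
Let $\mathcal{Z}(q,\xi)$ be the set of those varieties $Z=Z(\by,S(q,\xi))$, with $\by\in S(q,\xi)$, which satisfy $\deg Z\leq\vartheta^{-\dim Z}$. It has at most $\Lambda$ members. It remains to prove the covering property.

Fix $\bx\in X(B)$. Let $p_1,p_2,\dots$ be a uniformly random ordering of $\mathcal{P}$, and put
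\[
q_v:=p_1\cdots p_v,\qquad Z^{(v)}:=Z(\bx,S(q_v,\bx)).
\]
By Lemma \ref{lem:closure}$(iv)$, for each ordering there are at most $\Lambda$ indices with $Z^{(v)}\neq Z^{(v-1)}$. Taking expectations, we find an index $v$ with $w<v\leq w+L$ such that
\[
\Prob\big(Z^{(v)}\neq Z^{(v-1)}\big)\leq\Lambda/L\leq\eta/2 .
\]
By Lemma \ref{lem:closure}$(iii)$, at most $\Lambda w/\tau$ primes of $\mathcal{P}$ are bad for $(Z^{(v-1)},\bx)$. This pair is determined by $p_1,\dots,p_{v-1}$. Given these primes, $p_v$ is uniform on a set of at least $2\Lambda w/(\eta\tau)$ elements, so it is bad for $(Z^{(v-1)},\bx)$ with probability at most $\eta/2$. Therefore
\[
\Prob\big(p_v\text{ is bad for }(Z^{(v)},\bx)\big)\leq\eta .
\]
But $Z^{(v)}$ depends only on the \emph{set} $\{p_1,\dots,p_v\}$. By symmetry, the same bound holds with any one of $p_1,\dots,p_v$ in place of $p_v$. Hence for some ordering at least $(1-\eta)v$ of these primes are good for $(Z^{(v)},\bx)$. Their product $r$ divides $q_v$ and satisfies $r\geq P^{(1-\eta)w}=B^\vartheta$.

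Write $Z:=Z^{(v)}$ for this ordering, and suppose that $\deg Z>\vartheta^{-\dim Z}$. Then $\dim Z\geq1$. As $\deg Z\leq\Lambda$, Lemma \ref{lem:det} applies for large $B$. It gives a polynomial of degree at most $k(\deg Z)$ which vanishes on $S(q_v,\bx)\cap Z$ but not on $Z$. This contradicts Lemma \ref{lem:closure}$(ii)$. Thus $Z\in\mathcal{Z}(q_v,\bx\bmod q_v)$.
\end{proof}

\begin{rem}
The idea of comparing auxiliary hypersurfaces along a chain of squarefree moduli is due to Salberger \cite{Sal23}, who used it to reach codimension two. The symmetry argument above, which allows any codimension, is of the kind known as backwards analysis in the study of randomized algorithms \cite{Sei93}.
\end{rem}

\section{Subvarieties of small degree in a non-singular hypersurface}\label{sec:geo}

\subsection*{Notation and statements}

For $X\subset\Aff^N$, let $\Sigma(j,\delta)$ be the Zariski closure of the union of the irreducible subvarieties of $X$ of dimension $j$ and degree at most $\delta$. We bound its dimension by means of a projective statement.

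\begin{prop}\label{prop:gauss}
Let $V\subset\PP^m$ be a non-singular hypersurface of degree $d\geq2$. Let $Y\subset V$ be irreducible of dimension $s$, and put $c:=m-s$. Suppose that each point of a non-empty open subset of $Y$ lies on an irreducible $Z\subset Y$ with $\dim Z\geq c$ and $\deg Z\leq\delta$. Then
\[
d-1<2(\delta+s-2).
\]
\end{prop}

\begin{cor}\label{cor:sweep}
Let $N\geq4$, and let $X\subset\Aff^N$ be defined by a polynomial of degree $d\geq2$ with non-singular leading form.
\begin{itemize}
\item[$(i)$] If $2j>N$ and $\delta<d$, then $\Sigma(j,\delta)$ is empty.
\item[$(ii)$] If $d-1\geq2(\delta+N-4)$, then $\dim\Sigma(j,\delta)\leq N-j$.
\end{itemize}
\end{cor}

\subsection*{Remarks and related work}
\begin{itemize}
\item[$(i)$] The first part of the corollary is a familiar consequence of the Lefschetz hyperplane theorem.
\item[$(ii)$] When $N=2j$, the second part says that there are finitely many subvarieties of small degree in the middle dimension. For linear subspaces of a non-singular projective hypersurface, see Starr's appendix to \cite{BH06}. Proposition \ref{prop:gauss} is in the spirit of Zak's theorem on tangencies \cite{Zak93}: it plays the large degree of the Gauss map of $V$ against the slow variation of the tangent spaces of $Y$ along $Z$.
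\end{itemize}

\subsection*{Curves through a very general point}

We recall a standard inequality together with its proof.

\begin{lem}\label{lem:curves}
Let $\widetilde Y$ be a non-singular irreducible projective variety of dimension $s\geq1$, with canonical class $K$. There is a countable union $\Omega$ of proper closed subsets such that every irreducible curve $C\not\subset\Omega$ satisfies $K\cdot C\leq2g(C)-2$, where $g(C)$ is the geometric genus.
\end{lem}

\begin{proof}
The normalizations of the irreducible curves in $\widetilde Y$ occur as the fibres of countably many families. Each is a smooth projective morphism $\mathcal{C}\to U$ over a non-singular irreducible base, with a map $\phi:\mathcal{C}\to\widetilde Y$. Let $\Omega$ be the union of the closures of the images of those $\phi$ which are not dominant.

In a dominant family both sides of the inequality are constant, so one fibre suffices. After replacing $U$ by a suitable non-singular locally closed subvariety of dimension $s-1$, the map $\phi$ is dominant and generically finite. Then $K_{\mathcal{C}}-\phi^*K$ is effective. Intersecting with a general fibre and using adjunction gives the result.
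\end{proof}

\subsection*{Proof of Proposition \ref{prop:gauss}}

Put $E:=\CC^{m+1}$. Choose a resolution of singularities $\pi:\widetilde Y\to Y$ on which the Gauss map of $Y$ becomes a morphism. Thus there is a subbundle $\mathcal{T}\subset E\otimes\mathcal{O}_{\widetilde Y}$ of rank $s+1$ whose general fibre is the tangent space to the affine cone over $Y$. The quotient $\mathcal{N}:=(E\otimes\mathcal{O}_{\widetilde Y})/\mathcal{T}$ is globally generated of rank $c$. Let $H:=\pi^*\mathcal{O}(1)$.

\medskip\noindent\emph{A relation between Chern classes.}
The partial derivatives of the equation of $V$ have no common zero, so they define a surjection $E\otimes\mathcal{O}_{\widetilde Y}\to H^{\otimes(d-1)}$. Since $Y\subset V$, this map kills $\mathcal{T}$ at a general point, and hence everywhere. So $\mathcal{N}^\vee\otimes H^{\otimes(d-1)}$ has a nowhere vanishing section, and its top Chern class is zero:
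\begin{equation}\label{eq:chern}
\sum_{i=0}^{c}(-1)^i(d-1)^{c-i}\,c_i(\mathcal{N})\,H^{c-i}=0 .
\end{equation}

\medskip\noindent\emph{The first Chern class.}
Let $\mathcal{J}$ be the bundle of first-order principal parts of $H$, so that $c_1(\mathcal{J})=K+(s+1)H$. The natural map $E^\vee\otimes\mathcal{O}_{\widetilde Y}\to\mathcal{J}$ kills $\mathcal{N}^\vee$ generically, and hence everywhere. It induces a map $\mathcal{T}^\vee\to\mathcal{J}$ which is generically an isomorphism. Therefore
\begin{equation}\label{eq:c1}
c_1(\mathcal{N})=c_1(\mathcal{T}^\vee)=K+(s+1)H-R
\end{equation}
for an effective divisor $R$. Enlarge the set $\Omega$ of Lemma \ref{lem:curves} so that it contains $R$ and the locus where $\pi$ is not an isomorphism.

As $\CC$ is uncountable, the hypothesis gives a subvariety $Z$ of dimension $e\geq c$ and degree $\delta'\leq\delta$ through the image of a point outside $\Omega$. Its strict transform $\widetilde Z$ is not contained in $\Omega$. Cut $\widetilde Z$ by the pullbacks of $e-1$ very general hyperplanes. By Bertini's theorem we obtain an irreducible curve $C\not\subset\Omega$, which $\pi$ maps birationally onto a curve of degree $\delta'$. In particular $2g(C)-2\leq\delta'(\delta'-3)$. Put $a:=\delta+s-2\geq0$. By \eqref{eq:c1} and Lemma \ref{lem:curves},
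\begin{equation}\label{eq:slope}
c_1(\mathcal{N})\cdot H^{e-1}\cdot\widetilde Z\leq\delta'(\delta'-3)+(s+1)\delta'\leq a\delta' .
\end{equation}

\medskip\noindent\emph{The higher Chern classes.}
Let $1\leq i\leq c$. By Pieri's formula, $c_1^i-c_i$ is a sum of Schur classes. The Schur classes of a globally generated bundle, which include $c_i$, are non-negative on effective cycles \cite[Example 12.1.7]{Ful98}. Hence
\[
0\leq c_i(\mathcal{N})\cdot H^{e-i}\cdot\widetilde Z\leq c_1(\mathcal{N})^i\cdot H^{e-i}\cdot\widetilde Z .
\]
For nef classes $D$ and $H$ on an irreducible projective variety of dimension $e$, the Khovanskii--Teissier inequalities \cite[\S1.6]{Laz04} give
\[
(D^i\cdot H^{e-i})\,(H^e)^{i-1}\leq(D\cdot H^{e-1})^i .
\]
We apply this on $\widetilde Z$ with $D=c_1(\mathcal{N})$. Together with \eqref{eq:slope}, it yields
\[
0\leq c_i(\mathcal{N})\cdot H^{e-i}\cdot\widetilde Z\leq a^i\delta' .
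\]

\medskip\noindent\emph{Conclusion.}
Since $e\geq c$, we may intersect \eqref{eq:chern} with $H^{e-c}\cdot\widetilde Z$. Discarding the terms with $i$ even and positive, and dividing by $(d-1)^c\delta'$, we find
\[
1\leq\sum_{\substack{1\leq i\leq c\\ i\text{ odd}}}\Big(\frac{a}{d-1}\Big)^i .
\]
If $d-1\geq2a$, the right-hand side is at most $2/3$. Hence $d-1<2a$. \qed

\subsection*{Proof of Corollary \ref{cor:sweep}}

Let $\overline X\subset\PP^N$ be the closure of $X$. Its section by the hyperplane at infinity is non-singular. This is an open condition on the hyperplane, so for a general hyperplane $\Pi$ the section $V:=\overline X\cap\Pi$ is a non-singular hypersurface of degree $d$ in $\Pi\cong\PP^{N-1}$.

$(i)$ Let $Z\subset X$ be irreducible of dimension $j>N/2$. Then $\overline Z\cap\Pi$ has degree $\deg Z$ and codimension $i=N-1-j$ in $V$, and $2i<\dim V$. By the Lefschetz hyperplane theorem, $H^{2i}(V,\ZZ)$ is generated by the $i$-th power of the hyperplane class. So $d$ divides $\deg Z$.

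$(ii)$ The claim is trivial for $j\leq1$. Let $j\geq2$, and suppose that a component $Y$ of $\Sigma(j,\delta)$ has dimension $s>N-j$. The subvarieties in the definition of $\Sigma(j,\delta)$ are parametrized by a constructible subset of a finite union of Chow varieties. Their union is therefore constructible, and contains a dense open subset $Y^\circ$ of $Y$. We may assume that $Y^\circ$ meets no other component of $\Sigma(j,\delta)$. Then each of these subvarieties which meets $Y^\circ$ is contained in $Y$; in particular $s\geq j\geq2$.

For general $\Pi$, the section $Y':=\overline Y\cap\Pi$ is irreducible of dimension $s-1$ and meets $Y^\circ$. Its codimension in $\Pi$ is $N-s\leq j-1$. Each point of $Y^\circ\cap\Pi$ lies on an irreducible subvariety of $Y'$ of dimension at least $j-1$ and degree at most $\delta$. Proposition \ref{prop:gauss} gives
\[
d-1<2(\delta+s-3)\leq2(\delta+N-4),
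\]
contrary to the hypothesis. \qed

\section{Proof of Theorem \ref{thm:hyp}}\label{sec:hyp}

A non-singular form in at least three variables is irreducible, so $X$ is irreducible. Put $\theta_0:=d^{-1/(N-1)}<1/2$, and choose
\[
\theta_0<\vartheta<\theta<\min\{1/2,\ \theta_0+\varepsilon/2\}.
\]
For $0\leq j\leq N-1$ put $\delta_j:=\lfloor\vartheta^{-j}\rfloor$ and $\Sigma_j:=\Sigma(j,\delta_j)$. These varieties do not depend on $B$.

\begin{lem}\label{lem:dim}
The variety $\Sigma_j$ is empty if $2j>N$, and has dimension at most $N-j$ otherwise.
\end{lem}

\begin{proof}
We may assume that $j\geq2$. We have $\delta_j<\theta_0^{-j}=d\,\theta_0^{N-1-j}\leq d$, so the first claim follows from Corollary \ref{cor:sweep}$(i)$. Let $2j\leq N$. If $N=4$, then $\delta_j<d/2$, so $2\delta_j\leq d-1$. If $N\geq5$, then $N-1-j\geq2$, so $2\delta_j<d/2$; also $2(N-4)+1\leq2^{N-2}<d/2$. In both cases $2(\delta_j+N-4)\leq d-1$, and Corollary \ref{cor:sweep}$(ii)$ applies.
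\end{proof}

Apply Proposition \ref{prop:cover}. Fix $q\in\mathcal{Q}$ and $j\leq N/2$, and consider the points $\bx\in X(B)$ which lie on a $j$-dimensional member of $\mathcal{Z}(q,\bx\bmod q)$. All of them belong to $\Sigma_j$. The Zariski closure of $\Sigma_j\cap\ZZ^N$ is defined over $\QQ$ and has dimension at most $N-j$, so its integer points occupy $O(p^{N-j})$ classes modulo each prime $p$. As $q$ is squarefree with $O(1)$ prime factors, the points under consideration occupy $O(q^{N-j})$ classes modulo $q$. In each class they lie on $O(1)$ varieties of dimension $j$ and bounded degree, so by (B) the class contains $O((B/q)^j)$ of them. Their number is therefore
\begin{equation}\label{eq:count}
\ll q^{N-2j}B^j\leq B^{\theta N+(1-2\theta)j}.
\end{equation}
The exponent increases with $j$. By Lemma \ref{lem:dim}, no member of any $\mathcal{Z}(q,\xi)$ has dimension greater than $N/2$.

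If $N=2n+1$, then $j\leq n$ and \eqref{eq:count} is $O(B^{n+\theta})$. This proves $(ii)$.

Let $N=2n$. The dimensions $j\leq n-1$ contribute $O(B^{n-1+2\theta})$, and all remaining points lie on $\Sigma_n$. This variety has dimension at most $n$ and contains every $n$-dimensional affine subspace of $X$, so there are finitely many such subspaces. Let $Y$ be a component of the Zariski closure of $\Sigma_n\cap\ZZ^N$. Its integer points are dense, so it is defined over $\QQ$. If $\dim Y<n$, then $|Y(B)|\ll B^{n-1}$ by (B). If $\dim Y=n$ and $\deg Y\geq2$, we use Pila's bound \cite{Pil95} for irreducible affine varieties,
\[
|Y(B)|\ll_{Y,\varepsilon}B^{\dim Y-1+1/\deg Y+\varepsilon}\leq B^{n-1/2+\varepsilon}.
\]
In the remaining case $Y$ is an affine subspace of dimension $n$ defined over $\QQ$. This proves $(i)$. \qed

\section{Proofs of Theorems \ref{thm:values} and \ref{thm:paucity} and of Corollary \ref{cor:powers}}\label{sec:values}

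\begin{proof}[Proof of Theorem \ref{thm:paucity}]
Let $F$ and $G$ be the leading forms of $f$ and $g$. The form $F(\bx)-G(\by)$ is non-singular, so Theorem \ref{thm:hyp}$(i)$ applies to the hypersurface $X\subset\Aff^{2n}$ given by $f(\bx)=g(\by)$. The graph of each $\gamma\in\mathcal{G}(f,g)$ is an $n$-dimensional affine subspace of $X$, so $\mathcal{G}(f,g)$ is finite.

Let $Y\subset X$ be an $n$-dimensional affine subspace defined over $\QQ$. If its projection to the $\bx$-space is not surjective, then $Y(B)$ involves only $O(B^{n-1})$ points $\bx$. Otherwise $Y$ is the graph of a rational affine map $\gamma$ with $g\circ\gamma=f$. The linear part $M$ of $\gamma$ satisfies $G\circ M=F$, so $\nabla F$ vanishes on $\ker M$. Hence $M$ is invertible and $\gamma\in\mathcal{G}(f,g)$. The points of $X(B)$ outside all these subspaces number $O(B^{n-\kappa+\varepsilon})$, and the theorem follows.
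\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:values}]
The group $\mathcal{G}:=\mathcal{G}(f,f)$ is finite. For large $T$, choose $B\asymp T^{1/d}$ such that $|f(\bx)|\leq T$ whenever $|\bx|\leq B$. By Theorem \ref{thm:paucity}, this box contains $\gg B^n$ integer points among which no value of $f$ occurs more than $|\mathcal{G}|$ times. This gives the lower bound.

Now let $F$ be positive definite. For $\bx\in\ZZ^n$ put $\mu(\bx):=|\{\gamma\in\mathcal{G}:\gamma\bx\in\ZZ^n\}|\geq1$. If $D$ is a common denominator for the coefficients of the elements of $\mathcal{G}$, then $\mu$ is periodic modulo $D$. We define
\begin{equation}\label{eq:W}
W_f:=\frac{1}{D^n}\sum_{\bx\bmod D}\frac{1}{\mu(\bx)} .
\end{equation}
The set $\mathcal{D}:=\{\bx\in\ZZ^n:f(\bx)\leq T\}$ lies in a box $|\bx|\leq B$ with $B\asymp T^{1/d}$. Let $\nu(\bx)$ be the number of $\by\in\ZZ^n$ with $f(\by)=f(\bx)$; for $\bx\in\mathcal{D}$ all such $\by$ lie in $\mathcal{D}$. Only $O(B^{n-1})$ points of $\mathcal{D}$ are fixed by a non-trivial element of $\mathcal{G}$. So Theorem \ref{thm:paucity} shows that $\nu(\bx)=\mu(\bx)$ for all but $O(B^{n-\kappa+\varepsilon})$ points of $\mathcal{D}$. Since $f$ is bounded below, for large $T$ we obtain
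\[
R(f,T)=\sum_{\bx\in\mathcal{D}}\frac{1}{\nu(\bx)}=\sum_{\bx\in\mathcal{D}}\frac{1}{\mu(\bx)}+O(B^{n-\kappa+\varepsilon}).
\]
The region $f\leq T$ lies between two regions of the shape $F\leq T+O(T^{1-1/d})$. By the Lipschitz principle \cite{Dav51}, each class modulo $D$ contains $D^{-n}V_FT^{n/d}+O(T^{(n-1)/d})$ points of $\mathcal{D}$. Summing over the classes completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:powers}]
Apply Theorem \ref{thm:hyp}$(i)$ to the hypersurface $X$ defined by \eqref{eq:powers}. Let $Y\subset X$ be an $n$-dimensional affine subspace defined over $\QQ$ which contains a point with positive coordinates. Since $X$ is a cone and contains finitely many affine subspaces of this dimension, $Y$ passes through the origin.

The $2n$ coordinates restrict to non-zero linear forms on $Y$. Group them into classes of proportional forms. They span the dual of $Y$, so there are at least $n$ classes. The $d$-th powers of at most $d+1$ pairwise non-proportional linear forms are linearly independent, as one sees by restricting to a general plane and using a Vandermonde determinant. Since $2n\leq d$, the terms of \eqref{eq:powers} cancel within each class. Hence each class has at least two members, and so there are exactly $n$ classes, each with two members. By positivity, each class consists of one $x_i$ and one $y_l$, and $x_i=y_l$ on $Y$.

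Thus all but $O(B^{n-\kappa+\varepsilon})$ positive solutions have $\by$ equal to a permutation of $\bx$, which proves the first assertion. Now take $B=T^{1/d}$. For all but $O(B^{n-\kappa+\varepsilon})$ positive points $\bx$ with $\sum x_i^d\leq T$, the value $\sum x_i^d$ has exactly $n!$ positive representations. The number of positive points with $\sum x_i^d\leq T$ is
\[
\frac{\Gamma(1+1/d)^n}{\Gamma(1+n/d)}\,T^{n/d}+O(T^{(n-1)/d}),
\]
and the second assertion follows.
\end{proof}

\end{document}
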